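\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\def\be{\begin{equation}}
\def\ee{\end{equation}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Violation of strong cosmic censorship by gravitational collapse of a charged scalar field in de Sitter space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Numerical calculations of quasinormal modes indicate that a charged scalar field fails to enforce strong cosmic censorship for certain near-extremal Reissner-Nordstr\"om-de Sitter black holes. Working in spherical symmetry, we prove that this failure occurs in the nonlinear theory and that it can result from gravitational collapse. If the charge and mass of the field obey $|q|\ge\max(5\mu,160\sqrt\Lambda)$, an open set of smooth initial data on $S^3$, with no trapped spheres, forms black holes that extend across their Cauchy horizons as weak solutions. For perturbations of a pre-existing black hole, the failure occurs for every finite collection of charged scalar fields, whatever their charges and masses.
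\end{abstract}

\section{Introduction}

When the cosmological constant $\Lambda$ is positive, perturbations of a stable black hole decay exponentially, and this decay competes with the blueshift at the Cauchy horizon. Numerical work indicates that the decay wins for near-extremal Reissner-Nordstr\"om-de Sitter (RNdS) black holes \cite{Cardoso1,DRSrough}. This threatens Christodoulou's version of strong cosmic censorship \cite{Chr}, according to which the maximal development of generic data cannot be extended even as a weak solution.

One can object that these black holes cannot form unless the theory contains charged matter. Several studies suggested that a scalar field of large charge restores the conjecture \cite{Hod,Cardoso2,Mo}. Dias, Reall and Santos \cite{DRS} found otherwise. The ratio $\beta$ of the decay rate to the blueshift rate oscillates about its critical value $1/2$ as extremality is approached. These ``wiggles'' are non-perturbative in the scalar field charge, and they take $\beta$ above $1/2$. This conclusion rests on numerical solutions of a linear equation on an eternal black hole. It leaves open whether the violation survives backreaction, and whether it can occur in collapse.

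There has since been progress on separate parts of the problem. Hintz \cite{Hintz} located the near-extremal frequencies of a neutral field rigorously and listed the charged case as an open problem. Rossetti \cite{Rossetti}, building on Refs.~\cite{CGNS,VdM}, proved that the nonlinear spherically symmetric interior is extendible if the charged field is \emph{assumed} to decay fast enough along the event horizon. He noted that a counterexample requires this decay to be derived from Cauchy data. Nonlinear simulations, on the other hand, led the authors of Ref.~\cite{ZZ} to conclude that backreaction restores the conjecture. Finally, Kehle and Unger \cite{KU} formed charged black holes with prescribed parameters by characteristic gluing. Their method has been adapted to $\Lambda>0$ \cite{Marin,GRS,Tapia}. It produces special solutions, whereas a violation of strong cosmic censorship requires a non-negligible set of them.

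We will prove that, in spherical symmetry, \emph{an open set of smooth initial data with no trapped spheres collapses to black holes which violate Christodoulou's version of strong cosmic censorship}. We will also prove that \emph{no finite collection of charged scalar fields rescues the conjecture}. In particular, the $H^1$ conjecture for compact spherically symmetric data formulated in Ref.~\cite{Rossetti} is false for every non-zero charge and every mass. The proofs use no numerical input and assume no decay rate.

Throughout, initial data is smooth and spherically symmetric, and ``open'' refers to this class. Our results say nothing against the proposal to recover the conjecture by admitting rough data \cite{DSR}.

Section \ref{sec:background} gives the equations and states the results. Section \ref{sec:qnm} excludes growing modes, and section \ref{sec:NE} derives the wiggles. Sections \ref{sec:ext} and \ref{sec:int} treat the nonlinear problem, first away from the Cauchy horizon and then near it. Section \ref{sec:collapse} constructs the collapsing data. We close with a discussion in section \ref{sec:disc}.

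\section{Background}\label{sec:background}

\subsection{Equations of motion}

We consider finitely many complex scalar fields, with charges $q_i\neq0$, masses $\mu_i\ge0$ and action
\be
I=\frac1{16\pi}\int\dd^4x\sqrt{-g}\Big[R-2\Lambda-F^2-2\sum_i\big(|\D\Phi_i|^2+\mu_i^2|\Phi_i|^2\big)\Big],
\ee
where $F=\dd A$ and $\D\Phi_i=(\nabla-iq_iA)\Phi_i$. Complex conjugation lets us take $q_i>0$. We usually drop the index $i$. Terms quadratic in $\Phi$ are then summed over the fields.

In spherical symmetry $g=h+r^2\dd\Omega_2^2$ and $F=-(Q/r^2)\,\mathrm{vol}_h$, where $h$ is a two-dimensional metric. Define $\psi=r\Phi$, the renormalized Hawking mass $m$, and functions $S$ and $W$ by
\begin{gather}
f\equiv|\nabla r|^2=1-\frac{2m}r+\frac{Q^2}{r^2}-\frac{\Lambda r^2}3,\\
S=\frac{1-f}r-\frac{Q^2}{r^3}-\Lambda r-\mu^2r|\Phi|^2,\qquad W=\frac Sr+\mu^2 .
\end{gather}
Let $\tau_{ab}$ be the $h$-traceless part of $\Re(\D_a\Phi\overline{\D_b\Phi})$. The field equations give
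\begin{gather}
\nabla_a\nabla_br=\tfrac12Sh_{ab}-r\tau_{ab},\qquad \D^a\D_a\psi=W\psi,\label{cov1}\\
\dd Q=q\star\Im(\psi\overline{\D\psi}),\qquad
\dd m=r^2\tau(\nabla r,\cdot)+\tfrac12\mu^2|\psi|^2\dd r+\frac Qr\dd Q.\label{cov2}
\end{gather}
In null coordinates we write $h=-\Omega^2\dd u\,\dd v$, with $\star\dd v=\dd v$ and $\star\dd u=-\dd u$. In the gauge $A_v=0$ the evolution equations are
\begin{subequations}\label{null}
\begin{gather}
\partial_u\partial_vr=-\tfrac14\Omega^2S,\qquad
\D_u\D_v\psi=-\tfrac14\Omega^2\big(W-iqQ/r^2\big)\psi,\label{nulla}\\
\partial_u\partial_v\log\Omega^2=-2\Re(\D_u\Phi\overline{\D_v\Phi})+\frac{\Omega^2}{2r^2}\Big(1-f-\frac{2Q^2}{r^2}\Big),\label{nullb}\\
\partial_vQ=q\Im(\psi\overline{\D_v\psi}),\qquad \partial_vA_u=\frac{Q\Omega^2}{2r^2}.
\end{gather}
\end{subequations}
The equation for $\D_v\D_u\psi$ has the opposite sign of $iqQ$. The constraints are the equation for $\partial_uQ$, the Raychaudhuri equation
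\be\label{ray}
\partial_v(\Omega^{-2}\partial_vr)=-r\Omega^{-2}|\D_v\Phi|^2,
\ee
and its counterpart in $u$.

Away from $r=0$ this is a semilinear system, and we use its standard local theory \cite{Kommemi,KU}. The constraints propagate, and solutions depend continuously on their data. Smooth solutions continue as long as $\log r$, $\log\Omega$, the matter fields and their first derivatives stay bounded. Characteristic data has a development in a strip along the whole length of an initial cone.

\subsection{Reissner-Nordstr\"om-de Sitter black holes}

The RNdS solution has $\Phi=0$, constant $m$ and $Q>0$, $h=-f\dd t^2+\dd r^2/f$ and $A=-(Q/r)\dd t$. In terms of the radii $r_-<r_+<r_c$ of the Cauchy, event and cosmological horizons,
\be
\Delta\equiv r^2f=(r-r_+)(r-r_-)P(r),\qquad P=\tfrac\Lambda3(r_c-r)(r+r_-+r_++r_c).
\ee
The surface gravities are $\kappa_-,\kappa_+,\kappa_c$, and we put $r_m=(r_++r_c)/2$. At fixed $\Lambda$ we label the black hole by $r_+$ and $\sigma=1-r_-/r_+$. At extremality, $\sigma=0$, we have $0<\Lambda r_+^2<1/2$ and
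\be
Q^2=r_+^2(1-\Lambda r_+^2),\qquad P(r_+)=\gamma\equiv1-2\Lambda r_+^2 .
\ee
Near extremality $\kappa_\pm=\gamma\sigma/(2r_+)+O(\sigma^2)$. We will use black holes with
\be\label{range}
3/7<\Lambda r_+^2<1/2 .
\ee
At $\sigma=0$ this gives $r_c/r_+-1\le7\gamma/4<1/4$. We always take $\sigma$ small enough that $r_c<5r_+/4$ and $\kappa_c>\kappa_+$.

\subsection{Strong cosmic censorship}

We call a data set \emph{extendible} if its maximal development contains a black hole with a piece of Cauchy horizon that has two properties. First, $m$ remains bounded there. Second, the solution extends across it as a weak solution of the field equations, with metric and scalar fields that are continuous and have locally square integrable first derivatives. Christodoulou's version of the conjecture fails if a non-empty open set of data is extendible. We use the $C^\infty$ topology.

\begin{theorem}\label{thm1}
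Fix $\Lambda>0$ and any finite collection of fields with $q_i\ne0$ and $\mu_i\ge0$. There are non-extremal RNdS black holes, arbitrarily close to extremality, such that every smooth spherically symmetric data set sufficiently close to theirs on a Cauchy surface $S^1\times S^2$ is extendible.
\end{theorem}

\begin{theorem}\label{thm2}
Suppose also that one of the fields has $|q|\ge\max(5\mu,160\sqrt\Lambda)$. Then there is a non-empty open set of smooth spherically symmetric data sets on $S^3$ which are extendible and in which no symmetry sphere is future trapped or marginally trapped.
\end{theorem}

From now on we use units with $r_+=1$, unless $r_+$ is displayed.

\section{Quasinormal modes}\label{sec:qnm}

A spherical linear perturbation $\Phi=e^{-i\omega t}R(r)$ of RNdS satisfies
\be\label{radial}
R''+(K^2-\mu^2r^2\Delta)R=0,\qquad K=\omega r^2-er,\qquad e=qQ .
\ee
In this section a prime denotes $\Delta\,\dd/\dd r$, and a subscript $r$ denotes $\dd/\dd r$. Let $p=\omega-e/r$ and $\varpi=p(r_+)$. The ingoing and outgoing solutions are
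\be\label{jost}
R_+=\frac{\varphi_+}r\exp\Big(-i\int_{r_m}^r\frac{p\,\dd r}f\Big),\qquad
R_c=\frac{\varphi_c}r\exp\Big(i\int_{r_m}^r\frac{p\,\dd r}f\Big),
\ee
where $\varphi_+$ is analytic at $r_+$, $\varphi_c$ is analytic at $r_c$, and each equals $1$ at its horizon. Their Frobenius series are holomorphic in $\omega$ for $\Im\omega>-\kappa_+$. The quasinormal frequencies in this half-plane are the zeros of the Wronskian of $R_+$ and $R_c$. When $\sigma=0$ and $\omega$ is real, we say that there is a mode if $R_c$ is proportional to a solution of the form $R_+$ with $\varphi_+$ Lipschitz and $\varphi_+(r_+)=1$.

Charged fields can be unstable on RNdS \cite{Zhu,KZ}. We first show that this does not happen in the range \eqref{range}, using a multiplier identity of Morawetz type.

\begin{lemma}\label{lem:real}
If $e>0$, $\mu\ge0$, $\sigma\ge0$ and $r_c<5/4$, there is no mode with real $\omega$.
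\end{lemma}

\begin{proof}
For a mode, the constant flux $j=\Im(\bar RR')$ equals $-K|R|^2$ at $r_+$ and $K|R|^2$ at $r_c$. Since $p$ is increasing, $K$ must vanish at some $r_0\in(r_+,r_c)$. Thus $K=\omega r(r-r_0)$, and $\omega$, $K_r$ and $j$ are positive.

Put $w=K_r+i\mu^2r^2=|w|e^{i\chi}$, with $0\le\chi<\pi/2$. One finds $\chi_r=2\mu^2K/|w|^2$. For any solution $R$ define $a=R'-iKR$ and $Z=e^{-i\chi}\bar Ra$. Equation \eqref{radial} gives $a'=-iKa-i\Delta wR$, and so
\be
(|a|^2)'=-2\Delta|w|\Im Z,\qquad (\Re Z)'=(2K+\chi')\Im Z+|a|^2\cos\chi .
\ee
The terms in $\Im Z$ cancel if we set
\be
H[R]=\vartheta|a|^2+\Re Z,\qquad \vartheta=\frac K{\Delta|w|}+\frac{\mu^2K}{|w|^3},
\ee
which leaves $H'=(\vartheta'+\cos\chi)|a|^2$. With $l=|w|_r/|w|$,
\be\label{positive}
|w|(\vartheta'+\cos\chi)=K\Big[\frac2r+\frac2{r-r_0}-\frac{\Delta_r}\Delta-l\Big]+\frac{\mu^2\Delta}{|w|^2}(K_r-3Kl).
\ee
Here $l$ is a weighted mean of $2/(2r-r_0)$ and $2/r$. Hence $l>0$, and $l\le2/r$ for $r>r_0$. Also
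\[
\frac{\Delta_r}\Delta=\frac1{r-r_+}+\frac1{r-r_-}-\frac1{r_c-r}+\frac1{r+r_-+r_++r_c}.
\]
For $r<r_0$, the first two terms add up to more than $2/r$, and $1/(r_c-r)<2/(r_0-r)$. The bracket in \eqref{positive} is therefore negative, as is $K$, and $K_r-3Kl>0$. For $r>r_0$, the first two terms add up to less than $2/(r-r_0)$ and the last two have negative sum. The bracket is then positive, and $K_r-3Kl\ge\omega(5r_0-4r)>0$. So \eqref{positive} is positive on both sides of $r_0$. Since $a$ cannot vanish on an interval, $H$ is strictly increasing.

For a mode, $a=O(\Delta)$ at $r_c$, so $H[R]$ vanishes there. Likewise $H[\bar R]$ vanishes at $r_+$. It follows that $H[R]<0<H[\bar R]$ at $r_0$. But $\vartheta=K=0$ at $r_0$, where therefore $H[R]-H[\bar R]=2j\sin\chi\ge0$. This is a contradiction.
\end{proof}

Next we need an estimate that survives the extremal limit.

\begin{lemma}\label{lem:hor}
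Let $\Im\omega\ge-3\kappa_+/4$. There are constants $c,C>0$, uniform for small $\sigma>0$ and bounded $e,\mu$, such that
\be\label{lip}
|\partial_r\varphi_+|\le C/|\varpi|\qquad\text{for }\ r_+\le r\le\min(r_++c|\varpi|,\,r_m).
\ee
The quasinormal frequencies in this half-plane are uniformly bounded.
\end{lemma}

\begin{proof}
The function $\varphi=\varphi_+$ obeys $(f\varphi_r)_r-2ip\varphi_r=N\varphi$, with $N=f_r/r+\mu^2+ie/r^2$. Let $\mathcal E(r,s)=\exp(2i\int_s^rp\,\dd r/f)$. Since $2\kappa_+/f\le1/(r-r_+)+C$ on $(r_+,r_m]$, we have
\[
|\mathcal E|\le C\Big(\frac{r-r_+}{s-r_+}\Big)^{3/4},\qquad \int_{r_+}^r|\mathcal E|\,\dd s\le C(r-r_+).
\]
Solving for $f\varphi_r$ and integrating by parts gives
\be
f\varphi_r=\int_{r_+}^r\mathcal EN\varphi\,\dd s=-\frac{fN\varphi}{2ip}+\int_{r_+}^r\mathcal E\,\partial_s\Big(\frac{fN\varphi}{2ip}\Big)\dd s .
\ee
For small $c$ we have $|p|\ge|\varpi|/2$ on the stated interval. For $s\le r$, both $|f_r(s)|$ and $f(s)/(s-r_+)$ are at most $Cf(r)/(r-r_+)$. Hence
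\[
|\varphi_r(r)|\le C|\varpi|^{-1}\Big(1+(r-r_+)\sup_{[r_+,r]}|\varphi_r|\Big),
\]
which gives \eqref{lip} when $c$ is small.

The same argument applies at $r_c$. For large $|\omega|$ both estimates reach $r_m$. There $f\partial_r\log(rR)$ equals $-ip+O(1/|\omega|)$ for $R_+$ and $ip+O(1/|\omega|)$ for $R_c$, so the two solutions are independent.
\end{proof}

\begin{proposition}\label{prop:stable}
In the range \eqref{range}, with $\sigma>0$ small, no spherical quasinormal mode has $\Im\omega\ge0$.
\end{proposition}

\begin{proof}
Keep the metric fixed and move $(e,\mu)$ along a straight line to $(0,1)$. At the endpoint, flux conservation excludes real $\omega\ne0$. The identity
\[
\int(\Delta|R_r|^2+r^2|R|^2)\,\dd r=\int\omega^2r^4|R|^2\,\frac{\dd r}\Delta
\]
excludes $\omega=0$ and $\Im\omega>0$. By Lemmas \ref{lem:real} and \ref{lem:hor}, no zero of the Wronskian crosses the real axis or escapes to infinity along the way. The argument principle completes the proof.
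\end{proof}

\section{Near-extremal modes}\label{sec:NE}

Ref.~\cite{DRS} solved the near-horizon equation, and suggested that the wiggles would emerge on matching to an outer solution, as they do for near-extremal Kerr \cite{Detweiler,Yang}. We carry out this matching with control of the errors. The outer solution is not needed in closed form. It is enough to show that its reflection coefficient is small and non-zero.

Using the extremal value of $e$, define
\be
\varepsilon=\frac e\gamma,\qquad \delta^2=\varepsilon^2-\frac{\mu^2r_+^2}\gamma-\frac14 .
\ee
In addition to \eqref{range} we assume
\be\label{large}
\varepsilon^2\ge C_0\big(1+\mu^2r_+^2/\gamma\big),
\ee
where $C_0$ is a sufficiently large absolute constant. Then $\delta$ is large and $\delta<\varepsilon$. For any $q>0$ and $\mu\ge0$, condition \eqref{large} holds when $\Lambda r_+^2$ is close enough to $1/2$. If $q^2\gg\Lambda+\mu^2$, it holds throughout \eqref{range}.

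\subsection{The outer solution: WKB analysis}

Put $\xi=r-1$. When $\sigma=\varpi=0$ we have $K=er\xi$ and $\Delta=\xi^2P$. The point $\xi=0$ is then a regular singular point of \eqref{radial}, near which
\be
R_c\sim C_+\xi^{-1/2+i\delta}+C_-\xi^{-1/2-i\delta}.
\ee

\begin{lemma}\label{lem:outer}
We have $|C_-/C_+|\le C/\varepsilon$, with $C$ an absolute constant. For fixed $\Lambda,q,\mu$, the coefficient $C_-$ vanishes only at isolated values of $r_+$.
\end{lemma}

\begin{proof}
Define $x\in\mathbb R$ by $\dd x=\dd r/(\xi P)$. Equation \eqref{radial} becomes
\be
(\partial_x^2+\mathcal V)(\xi^{1/2}R)=0,\qquad \mathcal V=e^2r^2-\mu^2r^2P-\tfrac14P^2-\tfrac12\xi PP_r .
\ee
We have $0\le\xi\le2\gamma$ and $0\le P\le\gamma$. So \eqref{large} implies $\mathcal V\ge e^2/2$, $\mathcal V_r=O(e^2/\gamma)$ and $\mathcal V_{rr}=O(e^2/\gamma^2)$. Hence $\mathcal V_{xx}=\xi P\,O(e^2)$ and $\mathcal V_x^2=\xi P\,O(e^4)$, and
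\be
\mathcal I\equiv\int\big|\mathcal V^{-1/4}\partial_x^2\mathcal V^{-1/4}\big|\,\dd x\le\frac Ce\int\dd r\le\frac{2C}\varepsilon .
\ee
Olver's theorem \cite[ch.~6, Theorem 2.2]{Olver} provides a solution $\mathcal V^{-1/4}\exp(i\int\mathcal V^{1/2}\dd x)(1+\epsilon)$ for which $\epsilon$ and $\mathcal V^{-1/2}\epsilon_x$ vanish at $x=+\infty$ and are everywhere bounded by $\exp\mathcal I-1$. This is the outgoing solution. As $x\to-\infty$, $\mathcal V$ tends exponentially to $\gamma^2\delta^2$ and $\log\xi-\gamma x$ tends to a constant. The bound on $C_-/C_+$ follows.

For the second statement, put $s=\Lambda r_+^2$. Then
\be\label{poly}
\gamma^2\delta^2=\Pi(s)\equiv\frac{q^2}\Lambda s(1-s)-\frac{\mu^2}\Lambda s(1-2s)-\frac{(1-2s)^2}4 .
\ee
Since $\Pi(0)<0<\Pi(1/2)$, there is exactly one root $s_*\in(0,1/2)$, and it is simple. Consider the Wronskian of $R_c$ with the Frobenius solution $\xi^{-1/2+i\delta}(1+\dots)$. It is real analytic on $(s_*,1/2)$, where it vanishes exactly when $C_-=0$, and it is continuous at $s_*$. At $s_*$ the Frobenius solution is real, whereas $R_c$ carries non-zero flux. The Wronskian is therefore non-zero at $s_*$, so its zeros are isolated.
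\end{proof}

\subsection{Matching}

Define
\be
\mathcal G(z)=\frac{\Gamma(z+2i\delta)}{\Gamma(z)},\qquad
\rho=\frac{C_-}{C_+}\,\frac{\Gamma(2i\delta)\,\Gamma(\frac12-i\varepsilon-i\delta)}{\Gamma(-2i\delta)\,\Gamma(\frac12-i\varepsilon+i\delta)} .
\ee
From $|\Gamma(\frac12+iy)|^2=\pi/\cosh\pi y$ and Lemma \ref{lem:outer} we obtain
\be\label{rho}
\frac{\cosh\pi(\varepsilon-\delta)}{\cosh\pi(\varepsilon+\delta)}\le2e^{-2\pi\delta},\qquad|\rho|\le C\delta^{-1}e^{-\pi\delta}.
\ee

\begin{proposition}\label{prop:match}
Fix $r_+$. Let $\sigma_n\to0$, and let $\omega_n$ be spherical quasinormal frequencies with $\Im\omega_n\ge-3\kappa_+/4$. Along a subsequence, $\varpi_n/\kappa_+$ has a finite limit $\nu$, and
\be\label{quant}
\mathcal G(z)=\rho\lim\sigma_n^{-2i\delta},\qquad z=\tfrac12-i(\nu-\varepsilon+\delta).
\ee
\end{proposition}

\begin{proof}
We pass to subsequences freely. By Lemma \ref{lem:hor} and Proposition \ref{prop:stable}, $\varpi_n$ has a real limit. If this limit were non-zero, \eqref{lip} would let us take the limit of $\varphi_+$ and obtain a real mode of the extremal black hole, contradicting Lemma \ref{lem:real}. Thus $d_n=\sigma_n+|\varpi_n|\to0$.

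For $d_n\le\xi\le r_m-1$, equation \eqref{radial} reads
\be
\xi^2R_{\xi\xi}+2\xi R_\xi+(\delta^2+\tfrac14)R=O(\xi+d_n/\xi)\,\big(|R|+|\xi R_\xi|\big).
\ee
Write $R=A_+\xi^{-1/2+i\delta}+A_-\xi^{-1/2-i\delta}$ by variation of parameters. By Gr\"onwall's inequality, the vector $(A_+,A_-)$ changes by a relative amount $O(1/T)$ between $\xi=Td_n$ and $\xi=1/T$, uniformly in $n$. At fixed $\xi>0$, $R_c$ converges to the outer solution.

Now put $\xi=\hat d_ny$, with $\hat d_n$ comparable to $d_n$. Suppose that a multiple of $R_+$ converges to a non-zero solution behaving as $B_+y^{-1/2+i\delta}+B_-y^{-1/2-i\delta}$ for large $y$. Letting $n\to\infty$ and then $T\to\infty$ gives
\be\label{ratio}
\frac{B_-}{B_+}\lim\hat d_n^{\,2i\delta}=\frac{C_-}{C_+}.
\ee
There are two cases.

Suppose first that $|\varpi_n|/\sigma_n\to\infty$. Since $\Im\varpi_n=O(\sigma_n)$, we have $\varpi_n/|\varpi_n|\to\pm1$. With $\hat d_n=|\varpi_n|/\gamma$, the limiting equation is
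\[
(y^2\partial_y)^2R+\big[(\varepsilon y\pm1)^2-\mu^2y^2/\gamma\big]R=0 .
\]
By \eqref{lip}, the limit of $R_+$ is $e^{\pm i/y}y^{-i\varepsilon}$ times a Lipschitz function which is non-zero at $y=0$. This identifies it as a multiple of the Whittaker function $W_{i\varepsilon,i\delta}(\mp2i/y)$. The expansion of this function at small argument \cite[\S13.14]{DLMF} gives
\be
\Big|\frac{B_-}{B_+}\Big|^2=e^{\pm2\pi\delta}\,\frac{\cosh\pi(\varepsilon+\delta)}{\cosh\pi(\varepsilon-\delta)}\ge\frac12 .
\ee
This contradicts \eqref{ratio} and Lemma \ref{lem:outer}.

Hence $\varpi_n/\kappa_+$ has a finite limit $\nu$, with $\Im\nu\ge-3/4$. With $\hat d_n=\sigma_n$, the limiting equation is
\[
\big(y(1+y)\partial_y\big)^2R+\big[(\varepsilon y+\nu/2)^2-\mu^2y(1+y)/\gamma\big]R=0 .
\]
The Frobenius solution at $y=0$ converges to
\be
y^{-i\nu/2}(1+y)^{i\nu/2-i\varepsilon}\,{}_2F_1\big(\tfrac12-i\varepsilon-i\delta,\ \tfrac12-i\varepsilon+i\delta;\ 1-i\nu;\ -y\big),
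\ee
whose large-$y$ coefficients are \cite[\S15.8]{DLMF}
\be
B_\pm=\frac{\Gamma(1-i\nu)\,\Gamma(\pm2i\delta)}{\Gamma(\frac12-i\varepsilon\pm i\delta)\,\Gamma(\frac12-i\nu+i\varepsilon\pm i\delta)} .
\ee
Substituting into \eqref{ratio} gives \eqref{quant}.
\end{proof}

Setting $\rho=0$ gives $z=0,-1,\dots$, the near-horizon frequencies of Ref.~\cite{DRS}. For small $\rho\ne0$, the first root moves to $z\approx\rho\sigma^{-2i\delta}/\Gamma(2i\delta)$. Since $-\Im\nu=1/2-\Re z$, this is the origin of the wiggles.

\subsection{The spectral gap}

To obtain a violation we must exclude \emph{every} root with $\Re z\ge0$.

\begin{lemma}\label{lem:gamma}
Let $\rho\ne0$. Suppose that $|\rho_1|=|\rho|$ and $|\arg(-\rho_1/\Gamma(2i\delta))|\le\pi/3$. Then $\mathcal G(z)=\rho_1$ has no solution with $\Re z\ge0$.
\end{lemma}

\begin{proof}
For $|z|\le\delta^{-1/4}$, Stirling's formula gives
\be\label{small}
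\mathcal G(z)=z\,\Gamma(2i\delta)\big[1+O(\delta^{-1/4}\log\delta)\big],\qquad|\Gamma(2i\delta)|\sim(\pi/\delta)^{1/2}e^{-\pi\delta}.
\ee
In the right half of this disc, $\mathcal G/\Gamma(2i\delta)$ is either zero or has argument less than $2\pi/3$ in absolute value. So the half-disc contains no solution.

On the imaginary axis,
\be
|\mathcal G(iy)|^2=\frac{y\sinh\pi y}{(y+2\delta)\sinh\pi(y+2\delta)}\ge\frac{|y|\,(1-e^{-2\pi|y|})}{|y|+2\delta}\,e^{-2\pi\delta}.
\ee
Together with \eqref{small}, this gives $|\mathcal G|\ge c\,\delta^{-3/4}e^{-\pi\delta}$ on the boundary of the region $\Re z\ge0$, $|z|\ge\delta^{-1/4}$, with $c$ an absolute constant. At infinity $\mathcal G\sim z^{2i\delta}$, which has modulus at least $e^{-\pi\delta}$. The function $1/\mathcal G$ is holomorphic in the region, so the maximum principle extends the bound to all of it. For large $\delta$ the bound exceeds $|\rho|$, by \eqref{rho}.
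\end{proof}

\begin{proposition}\label{prop:gap}
Let $r_+$ satisfy \eqref{range}, and \eqref{large} for each field. Apart from countably many such $r_+$, the following holds. There are a constant $c>0$ and a sequence of intervals of $\sigma$, accumulating at $0$, in which every spherical quasinormal frequency of every field has $-\Im\omega>(\frac12+c)\kappa_-$.
\end{proposition}

\begin{proof}
Fields with equal $(q,\mu)$ have equal spectra, so we may assume that these pairs are distinct. The polynomials $\Pi_i$ of \eqref{poly} are then distinct. They have simple roots and all equal $-1/4$ at $s=0$, so no two have the same set of roots. Their square roots therefore have different monodromies and are linearly independent. It follows that each non-trivial integer relation among the $\delta_i$ holds only at isolated $r_+$. Discard these countably many values, together with those at which some $\rho_i$ vanishes.

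By Kronecker's theorem, the curve $(\sigma^{-2i\delta_i})_i$ visits every open subset of the torus at arbitrarily small $\sigma$. So there are intervals accumulating at $0$ in which
\be
\big|\arg\big(-\rho_i\sigma^{-2i\delta_i}/\Gamma(2i\delta_i)\big)\big|<\pi/3\qquad\text{for all }i.
\ee
If no $c$ worked for all sufficiently small $\sigma$ in these intervals, one field would have a sequence of frequencies with $\sigma_n\to0$ and $\liminf\Im\omega_n/\kappa_-\ge-1/2$. Since $\kappa_-/\kappa_+\to1$, Proposition \ref{prop:match} would give a root with $\Re z\ge0$. This contradicts Lemma \ref{lem:gamma}.
\end{proof}

\section{Nonlinear decay}\label{sec:ext}

Fix a black hole given by Proposition \ref{prop:gap}, with $\sigma$ small. From now on its quantities are denoted $m_0,Q_0,f_0$. Choose
\be\label{rates}
\kappa_-/2<\alpha<\alpha_0<3\kappa_+/4
\ee
such that no spherical quasinormal frequency has $\Im\omega\ge-\alpha_0$. We will show that nonlinear perturbations decay like $e^{-\alpha t}$ in a region $r_1\le r\le r_2$, for any $r_1\in(r_-,r_+)$ and $r_2>r_c$. The proof combines the redshift effect \cite{DR} with a scheme from the stability theory of shock profiles \cite{MZ}, in which a damping estimate recovers the derivative lost in Duhamel's formula.

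\subsection{Choice of gauge}

Let $b(r)=B(r-r_m)$, with $B$ large enough that $f_0+b^2>0$ on $[r_1,r_2]$. We use slices whose future unit normal $n$ and outward unit tangent $e_1$ satisfy
\be
n(r)=b,\qquad e_1(r)=E\equiv\sqrt{f+b^2}.
\ee
While $E>0$, these conditions fix the frame pointwise, and the slices are the integral curves of $e_1$. The metric becomes
\be
h=E^{-2}(\dd r-c_+\dd t)(\dd r-c_-\dd t),\qquad c_\pm=JE(b\pm E),
\ee
and we normalize $t$ by $J=1$ at $r_1$. We take $A=A_t\dd t$, with $A_t=-Q/r$ at $r_1$. Let $\nabla_{e_1}n=\mathcal Ke_1$. The components of the first equation in \eqref{cov1}, and the definition of $Q$, give
\be\label{gauge}
\partial_r\log J=\frac r{E^2}\Big(\tau_{nn}+\tau_{11}-\frac bE\tau_{n1}\Big),\qquad
\mathcal K=b_r+\frac rE\tau_{n1},\qquad \partial_rA_t=\frac{JQ}{r^2}.
\ee

On the background, $J=1$ and the slices cross both future horizons. The speed $c_+$ vanishes only at $r_+$, with slope $\kappa_+$. The speed $c_-$ vanishes only at $r_c$, with slope $\kappa_c$. Both are negative at $r_1$ and positive at $r_2$, so no boundary conditions are needed.

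Write $\D\psi=X_+(\dd r-c_+\dd t)+X_-(\dd r-c_-\dd t)$. The scalar equation is equivalent to
\be\label{system}
\D_tX_\pm+\partial_r(c_\pm X_\pm)=\frac J2\Big(\frac{iqQ}{r^2}\pm W\Big)\psi,\qquad
\D_t\psi=-c_+X_+-c_-X_-,
\ee
together with the constraint $\partial_r\psi=X_++X_-$, which is preserved in time. Let $\mathcal H_k$ be the space of triples $U=(\psi,X_+,X_-)$ in $H^k([r_1,r_2])$ obeying this constraint, with norm $\|U\|_k$. We measure the perturbation by
\be
\eta(t)=|m(t,r_1)-m_0|+|Q(t,r_1)-Q_0|+\|U(t)\|_2 .
\ee
By \eqref{cov2} and \eqref{gauge}, $\dd m$, $\dd Q$ and $\partial_r\log J$ are quadratic in $U$. So, while $\eta$ is small, radial integration shows that all coefficients in \eqref{system} differ from their background values by $O(\eta)$ in $H^3$. Hence
\be\label{duhamel}
\partial_tU=\mathcal LU+\mathcal N,\qquad\|\mathcal N\|_1\le C\eta\|U\|_2,\qquad|\partial_tm|+|\partial_tQ|\le C\|U\|_2^2,
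\ee
where $\mathcal L$ is the background operator. Both $\partial_tU$ and $\mathcal LU$ obey the constraint, so $\mathcal N\in\mathcal H_1$.

\subsection{The decay estimate}

\begin{proposition}\label{prop:decay}
For smooth data with $\eta_0=\eta(0)$ sufficiently small, the solution exists for all $t\ge0$, with $\eta\le C\eta_0$ and $\|U\|_2\le C\eta_0e^{-\alpha t}$.
\end{proposition}

\begin{proof}
\emph{Redshift.} For $k=1,2$ define
\[
\mathcal E_k=\sum_\pm\int\varrho_\pm|\partial_r^kX_\pm|^2\dd r,\qquad
\varrho_+=e^{-B_1(r-r_+)^2},\qquad\varrho_-=e^{-B_1(r-r_c)^2}.
\]
Differentiate \eqref{system} $k$ times and integrate by parts. The boundary terms are non-positive, and the constraint gives $\|\psi\|_{H^k}\le C\|U\|_{k-1}$. Therefore
\be
\frac{\dd\mathcal E_k}{\dd t}\le\sum_\pm\int\big[c_\pm\partial_r\log\varrho_\pm-(2k+1)\partial_rc_\pm\big]\varrho_\pm|\partial_r^kX_\pm|^2\dd r+C\mathcal E_k^{1/2}\|U\|_{k-1}.
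\ee
On the background, the second term in the bracket is at most $-3\kappa_+$ at the zero of $c_\pm$. The first term is negative elsewhere and proportional to $B_1$. For large $B_1$ the bracket is thus at most $-5\kappa_+/2$ everywhere, and for small $\eta$ it remains below $-9\kappa_+/4$. This gives
\be\label{damp}
\frac{\dd\mathcal E_k}{\dd t}\le-2\kappa_+\mathcal E_k+C\|U\|_{k-1}^2,\qquad
\|U\|_k^2\le C\big(\mathcal E_k+\|U\|_{k-1}^2\big),
\ee
for both the linear and the nonlinear equations.

\emph{Linear decay.} The linear system defines strongly continuous semigroups on $\mathcal H_0$ and $\mathcal H_1$. By \eqref{damp} with $k=1$,
\[
\|e^{t\mathcal L}U\|_1\le Ce^{-\kappa_+t}\|U\|_1+C(t)\|U\|_0 .
\]
The embedding $\mathcal H_1\subset\mathcal H_0$ is compact. By Hennion's theorem \cite{Hennion}, these two facts imply that the essential spectral radius of $e^{\mathcal L}$ on $\mathcal H_1$ is at most $e^{-\kappa_+}$. Any spectrum of modulus at least $e^{-\alpha_0}$ therefore belongs to a finite-dimensional subspace invariant under the semigroup. If this subspace were non-trivial, there would be a solution $e^{-i\omega t}\psi(r)$ with $\Im\omega\ge-\alpha_0$ and $0\neq\psi\in H^2\subset C^1$.

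At each horizon the indicial exponents for $\psi$ are $0$ and $ip/\kappa$, and the latter has real part less than $1$. The second local solution, which is logarithmic if $p=0$, is not $C^1$. So $\psi$ is analytic at both horizons and is a quasinormal mode, contrary to the choice of $\alpha_0$. We conclude that $\|e^{t\mathcal L}U\|_1\le Ce^{-\alpha_0t}\|U\|_1$.

\emph{Nonlinear decay.} Suppose that $\eta\le\eta_*$ on $[0,T]$, and let $Z_k=\sup_{[0,T]}e^{\alpha t}\|U\|_k$. Duhamel's formula, and \eqref{damp} with $k=2$, give respectively
\[
Z_1\le C\eta_0+C\eta_*Z_2,\qquad Z_2\le C\eta_0+CZ_1 .
\]
For small $\eta_*$ these imply $Z_2\le C\eta_0$. The last inequality in \eqref{duhamel} then gives $\eta\le C\eta_0$, which improves the assumption when $\eta_0$ is small. The bounds keep the Cauchy data on the slices uniformly regular and the boundaries spacelike, so the solution continues for all $t$.
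\end{proof}

In particular, $m$ and $Q$ converge exponentially to the parameters of a nearby RNdS black hole.

\section{The Cauchy horizon}\label{sec:int}

The threshold $\alpha>\kappa_-/2$ is the one found in Ref.~\cite{Rossetti}. We can give a short direct proof of extendibility because $r_1$ may be taken close to $r_-$.

\begin{proposition}\label{prop:int}
If $r_1$ is close enough to $r_-$, and $\eta_0$ is then taken small enough, any data whose development contains the initial slice of Proposition \ref{prop:decay} is extendible.
\end{proposition}

\begin{proof}
\emph{Absence of mass inflation.} Introduce null coordinates with $u=-t$ and $v=t$ on the spacelike curve $r=r_1$. We solve in its future domain of dependence, $u\le0\le u+v$. Put $\lambda=\partial_vr$ and $k=-\Omega^2/(2\lambda)$. On the initial curve $\Omega^2=-J^2f$, $\lambda=Jf/2$ and $k=J$. Proposition \ref{prop:decay} gives there
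\[
|\psi|+|\D_v\psi|\le\eta_1e^{-\alpha t},\qquad|m-m_0|+|Q-Q_0|+|k-1|\le\eta_1,\qquad\lambda_0/2\le-\lambda\le2\lambda_0,
\]
where $\eta_1=C(r_1)\eta_0$ and $\lambda_0=|f_0(r_1)|/2$. Note that $\lambda_0\to0$ as $r_1\to r_-$. From \eqref{cov2}, \eqref{nulla} and \eqref{ray},
\be\label{transport}
\begin{gathered}
\partial_u\log|\lambda|=\frac{kS}2,\qquad\partial_v\log k=-\frac{r|\D_v\Phi|^2}{|\lambda|},\\
\partial_vm=\frac{r^2f|\D_v\Phi|^2}{2\lambda}+\frac{\mu^2|\psi|^2\lambda}2+\frac{Q\,\partial_vQ}r .
\end{gathered}
\ee
Choose $\alpha<\kappa_1<\kappa_-<\kappa_2<2\alpha$, and make the bootstrap assumptions
\be\label{boot}
|r-r_-|,\ |m-m_0|,\ |Q-Q_0|,\ |k-1|,\ |\psi|\le\theta,\qquad|\D_v\psi|\le2\eta_1e^{-\alpha v}.
\ee
The function $S$ depends only on $(r,m,Q,\psi)$, and equals $-2\kappa_-$ at $(r_-,m_0,Q_0,0)$. We can therefore fix $\theta$ so small that \eqref{boot} implies $\kappa_1\le-kS/2\le\kappa_2$. Then
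\be\label{lambda}
\tfrac12\lambda_0e^{-\kappa_2(u+v)}\le|\lambda|\le2\lambda_0e^{-\kappa_1(u+v)},
\ee
and $\Omega^2$ is comparable to $|\lambda|$.

In the next three estimates $C$ does not depend on $r_1$. Integration in $v$ gives
\[
|r-r_-|\le r_1-r_-+C\lambda_0,\qquad|\psi|\le C\eta_1e^{\alpha u}.
\]
Integrating \eqref{nulla} in $u$, and using $\alpha<\kappa_1$,
\[
|\D_v\psi|\le\eta_1e^{-\alpha v}+C\lambda_0\eta_1\int_{-v}^ue^{-\kappa_1(u'+v)+\alpha u'}\dd u'\le(1+C\lambda_0)\,\eta_1e^{-\alpha v}.
\]
Finally, $r\D_v\Phi=\D_v\psi-\lambda\Phi$ and $\kappa_2<2\alpha$, so
\be
\int_{-u}^v\frac{|\D_v\Phi|^2}{|\lambda|}\,\dd v'\le\frac{C\eta_1^2}{\lambda_0}.
\ee
This is the step that needs $\alpha>\kappa_-/2$. It shows that $Q$, $m$ and $\log k$ change by at most $C\eta_1^2/\lambda_0$. Taking first $r_1-r_-$ and then $\eta_0$ small improves all of \eqref{boot}. The remaining first derivatives are bounded on bounded sets by integrating \eqref{null}. So the solution exists in the whole region, and $m$ is bounded.

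\emph{Regularity.} Restrict to $-1\le u\le0$. By \eqref{null} and \eqref{lambda}, the quantities $r$, $\psi$, $Q$, $A_u$, $\partial_ur$ and $\D_u\psi$ have $v$-derivatives of size $O(e^{-\alpha v})$. By \eqref{nullb} the same holds for $\partial_u\log\Omega^2$. Define
\be
V=-\int_v^\infty\Omega^2(-1,v')\,\dd v',\qquad\widetilde\Omega^2=\frac{\Omega^2(u,v)}{\Omega^2(-1,v)},
\ee
so that $h=-\widetilde\Omega^2\dd u\,\dd V$. Then $\Psi=(r,\log\widetilde\Omega^2,\psi)$, $\partial_u\Psi$, $Q$ and $A_u$ extend continuously to $V=0$. Moreover,
\be
\int\sup_u|\partial_V\Psi|^2\,\dd V\le C\int^\infty e^{(\kappa_2-2\alpha)v}\,\dd v<\infty .
\ee

\emph{Extension.} We pose a characteristic problem on the rectangle $-1\le u\le-1+\epsilon$, $|V|\le\epsilon$. On $V=-\epsilon$ we use the existing solution. On $u=-1$ we set $\widetilde\Omega=1$, continue $\Phi$ past $V=0$ as an arbitrary $H^1$ function, and find $r$ from \eqref{ray}.

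Equations \eqref{null} express $\partial_u\partial_V\Psi$ as a function that is smooth in $(\Psi,Q,A_u)$ and affine in each of $\partial_u\Psi$ and $\partial_V\Psi$ separately. They express $\partial_VQ$ and $\partial_VA_u$ as affine functions of $\partial_V\Psi$. In the norm
\[
\sup|(\Psi,Q,A_u)|+\big\|\sup_V|\partial_u\Psi|\big\|_{L^2_u}+\big\|\sup_u|\partial_V\Psi|\big\|_{L^2_V},
\]
the integrated equations gain a factor $\epsilon^{1/2}$ by the Cauchy-Schwarz inequality. For small $\epsilon$, Picard iteration therefore gives a unique solution, which depends continuously on the data in $H^1$. It agrees with the original solution for $V<0$.

Now approximate $\Phi(-1,\cdot)$ in $H^1$ by smooth functions that agree with it near $V=-\epsilon$. The resulting solutions are smooth and obey the constraints. They converge uniformly and in $H^1$, so their limit solves all the field equations weakly.

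It remains to check that $V=0$ is a boundary of the maximal development. Suppose that points approaching $V=0$ accumulated at a point of the development. Any later point would have the whole curve $r=r_1$, $t>1$ in its past. Its past would then contain the timelike curve $r=r_m$, which has infinite length. This is impossible in a globally hyperbolic spacetime. Attaching the interior of the rectangle therefore gives a proper Hausdorff extension.
\end{proof}

The freedom to choose $\Phi$ for $V>0$ shows that the initial data does not determine the extension.

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $\Lambda r_+^2$ close enough to $1/2$ that \eqref{large} holds for all the fields, and take a black hole from Proposition \ref{prop:gap}. Its periodic identification has a Cauchy surface $S^1\times S^2$, whose future development contains a compact slice $r_1\le r\le r_2$ of constant $t$. By continuous dependence, nearby data produces such a slice with $\eta_0$ as small as we wish. Proposition \ref{prop:int} then applies.
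\end{proof}

\section{Gravitational collapse}\label{sec:collapse}

To prove Theorem \ref{thm2} we must reach such a slice from untrapped data. Following Kehle and Unger \cite{KU}, we deposit the charge with an oscillating pulse on an outgoing null cone and then evolve backwards. Their construction matches transverse derivatives to a finite order. We do not need to match them, because Proposition \ref{prop:int} tolerates small errors. This is why we can obtain smooth data and an explicit bound on $q$.

Fix $r_+$ as in Proposition \ref{prop:gap}. We use the field singled out in Theorem \ref{thm2} and set the others to zero. In units $r_+=1$ we have $q\ge100$ and $q\ge5\mu$. The extremal charge $Q_{\rm ext}=\sqrt{1-\Lambda}$ lies between $0.70$ and $0.76$.

\subsection{Data on a null cone}

In this subsection a prime denotes $\partial_v$. Choose a real $\zeta\in C_c^\infty(0,1)$ with $\int\zeta^2=1$ and $\int\zeta'^2\le10$, which is possible because $\pi^2<10$. On the cone $u=0$, $0\le v\le1$, set
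\be
\Omega=1,\qquad A_v=0,\qquad\Phi=\sqrt a\,\zeta(v)e^{-iv},\qquad\frac1{2q}\le a\le\frac1q .
\ee
With $Y=-4r\partial_ur$ we have $f=Yr'/r$, and the equations on the cone are
\be
r''=-a(\zeta^2+\zeta'^2)r,\qquad Q'=qar^2\zeta^2,\qquad Y'=1-\frac{Q^2}{r^2}-\Lambda r^2-\mu^2ar^2\zeta^2 .
\ee
We impose
\be
r(1)=\hat r,\qquad r'(1)=\hat\lambda,\qquad Q(0)=0,\qquad Y(0)=\frac{r(1-\Lambda r^2/3)}{r'}\Big|_{v=0}.
\ee
The last two conditions say that $m=Q=0$ on the sphere $S_0$ at $v=0$.

Consider first $\hat r=1$ and $\hat\lambda=0$. Integrating backwards gives $0\le r'\le11a$, $r'(0)>0$ and $0.89\le r\le1$. Hence $0\le Q\le1$ and
\be
0.79\,qa\le Q(1)\le qa,\qquad Y\ge\frac q{15}-1-\frac{\mu^2}q\ge\frac{2q}{75}-1>0 .
\ee
So $Q(1)-Q_{\rm ext}$ has opposite signs at the two ends of the range of $a$. These signs, and the positivity of $r'(0)$ and $Y$, persist for $\hat r$ near $1$ and $|\hat\lambda|\le\hat\lambda_0$, with $\hat\lambda_0$ small. Also $f(1)=Y(1)\hat\lambda/\hat r$ has opposite signs at $\hat\lambda=\pm\hat\lambda_0$. By the Poincar\'e-Miranda theorem, we can choose $(a,\hat\lambda)$ to give $(r,Q,f)$ any value near $(1,Q_{\rm ext},0)$ at $v=1$.

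Now take a black hole from Proposition \ref{prop:gap} with small $\sigma$. Choose $r_1$ as in Proposition \ref{prop:int}, and choose $\hat r\in(r_-,r_1)$. We can then arrange that $Q(1)=Q_0$ and $f(1)=f_0(\hat r)$, so that $m(1)=m_0$. As $\sigma\to0$, the parameters $(a,\hat\lambda,\hat r)$ stay in a fixed compact set.

\subsection{Cauchy data}

On the ingoing cone $v=1$, $u\le0$, prescribe $\Phi=0$, $\Omega=1$ and $A_u=0$, so that $r=\hat r-Y(1)u/(4\hat r)$. Solve backwards in the strip $-u_0\le u\le0$, $0\le v\le1$. By compactness, $u_0$ can be chosen independently of $\sigma$. We take it small enough that $\partial_ur<0$ and $r<r_m$ throughout the strip, and $\partial_vr>0$ on the side $v=0$. The scalar field vanishes near $v=1$. By Birkhoff's theorem we can therefore attach the chosen RNdS solution smoothly in $v\ge1$, $u\le0$.

Since $\hat r>1-\sigma$, the sphere $(-u_0,1)$ lies in the static region of RNdS when $\sigma$ is small. Thus $\partial_vr>0$ there. Equation \eqref{ray} then gives $\partial_vr>0$ on the whole side $u=-u_0$. By staying close to the two sides $v=0$ and $u=-u_0$, we can draw a spacelike curve from $S_0$ into the static region along which $\partial_vr>0>\partial_ur$.

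Continue this curve across the future cosmological horizon, ending with a segment of constant $r>r_c$. In that region the Killing coordinate is spacelike. Reflection in it, combined with charge conjugation, is a symmetry of the solution. We use this symmetry to double the data. The result is a smooth data set on a cylinder $\Sigma_0$, bounded by $S_0$ and its mirror image. At every sphere, at least one future null expansion is positive. Because $\hat r<r_1$, the interior of the development of $\Sigma_0$ contains the exact RNdS slices $r_1\le r\le r_2$ at large $t$.

Proposition \ref{prop:int} and continuous dependence now give the following statement.
\begin{quote}
$(*)$ Any smooth spherically symmetric data set containing a cylinder on which it is sufficiently close to the data on $\Sigma_0$ is extendible.
\end{quote}

It remains to cap off the two ends. Between $S_0$ and the static region, $r$ is a coordinate on the slice. In the gauge $A_r=0$, the data there is described by the free functions $b=n(r)$, $\Phi$ and $\D_n\Phi$. The constraints are the radial components of \eqref{cov2}, which are ordinary differential equations for $m$ and $Q$, together with the formula for $\mathcal K$ in \eqref{gauge}.

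Extend $b$ smoothly down to $r=0$, so that it vanishes near the centre. Extend $\Phi$ and $\D_n\Phi$ smoothly inside $S_0$, and cut them off in a layer of width $\epsilon$ just inside $S_0$. Since $\Phi=0$ on $S_0$, the derivative $\partial_r\Phi$ stays bounded as $\epsilon\to0$. Now integrate the constraints outwards from $m=Q=0$ at the centre. The data is exactly de Sitter up to the layer, and the layer contributes only $O(\epsilon)$ to $m$ and $Q$. In particular the centre is smooth, and $f>0$ throughout the cap.

Outside $S_0$ we keep the old free functions. The solution of the constraints then changes by $O(\epsilon)$ in every $C^k$ norm. In the static region it is RNdS with parameters changed by $O(\epsilon)$, and we continue and double it as before.

We have constructed smooth data on $S^3$ whose restriction to the cylinder tends to the data on $\Sigma_0$ as $\epsilon\to0$. Fix $\epsilon$ small. By $(*)$, this data set and all those near it are extendible. They all have a positive future null expansion at every symmetry sphere. This proves Theorem \ref{thm2}. \qed

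\subsection{Comparison with other work}

Refs.~\cite{Hod,Cardoso2,Mo} found $\beta<1/2$ at large scalar field charge. As Ref.~\cite{DRS} explained, the order of limits matters. We fix the charge and then approach extremality. Equation \eqref{quant} shows that in this limit the wiggles have period $\pi/\delta$ in $\log\sigma$. Their amplitude is controlled by the outer reflection coefficient $C_-/C_+$.

Our theorems show that backreaction does not restore the conjecture, contrary to the conclusion of Ref.~\cite{ZZ}. They do not conflict with the simulations reported there. A pulse of finite amplitude can move the black hole out of the narrow range of parameters in which $\beta>1/2$. Such data lies outside our open sets.

\section{Discussion}\label{sec:disc}

We have shown that charged scalar matter can create black holes which violate strong cosmic censorship, and that this outcome is stable under smooth spherically symmetric perturbations. Requiring black holes to form dynamically therefore does not save the conjecture in this class. Ref.~\cite{DRS} suggested that an infinite tower of charged fields might enforce it. Theorem \ref{thm1} shows that no finite truncation of such a tower does.

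The main restriction is spherical symmetry. Higher multipoles have wiggles with different periods, and removing the symmetry would require control of these and of gravitoelectromagnetic perturbations. We have not attempted this. Our results also concern only the part of the Cauchy horizon near timelike infinity, and the constants in Theorem \ref{thm2} have not been optimized.

Finally, the open sets we obtain are expected to be extremely small, because the final black hole must lie in a narrow window near extremality. The analysis is also classical, and quantum fields are expected to be more singular at the Cauchy horizon \cite{HWZ}. Our result is a statement about the determinism of the classical equations, and we do not expect it to bear on astrophysical black holes.

\begin{thebibliography}{99}
\bibitem{Cardoso1} V.~Cardoso, J.~L.~Costa, K.~Destounis, P.~Hintz and A.~Jansen, \emph{Quasinormal modes and strong cosmic censorship}, arXiv:1711.10502.
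\bibitem{DRSrough} O.~J.~C.~Dias, H.~S.~Reall and J.~E.~Santos, \emph{Strong cosmic censorship: taking the rough with the smooth}, arXiv:1808.02895.
\bibitem{Chr} D.~Christodoulou, \emph{The formation of black holes in general relativity}, arXiv:0805.3880.
\bibitem{Hod} S.~Hod, \emph{Strong cosmic censorship in charged black-hole spacetimes: as strong as ever}, arXiv:1801.07261.
\bibitem{Cardoso2} V.~Cardoso, J.~L.~Costa, K.~Destounis, P.~Hintz and A.~Jansen, \emph{Strong cosmic censorship in charged black-hole spacetimes: still subtle}, arXiv:1808.03631.
\bibitem{Mo} Y.~Mo, Y.~Tian, B.~Wang, H.~Zhang and Z.~Zhong, \emph{Strong cosmic censorship for the massless charged scalar field in the Reissner-Nordstrom-de Sitter spacetime}, arXiv:1808.03635.
\bibitem{DRS} O.~J.~C.~Dias, H.~S.~Reall and J.~E.~Santos, \emph{Strong cosmic censorship for charged de Sitter black holes with a charged scalar field}, arXiv:1808.04832.
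\bibitem{Hintz} P.~Hintz, \emph{Quasinormal modes of near-extremal Reissner-Nordstr\"om-de Sitter spacetimes}, arXiv:2504.01734.
\bibitem{Rossetti} F.~Rossetti, \emph{Strong cosmic censorship for the spherically symmetric Einstein-Maxwell-charged-Klein-Gordon system with positive $\Lambda$: stability of the Cauchy horizon and $H^1$ extensions}, arXiv:2309.14420.
\bibitem{CGNS} J.~L.~Costa, P.~M.~Gir\~ao, J.~Nat\'ario and J.~D.~Silva, \emph{On the occurrence of mass inflation for the Einstein-Maxwell-scalar field system with a cosmological constant and an exponential Price law}, arXiv:1707.08975.
\bibitem{VdM} M.~Van de Moortel, \emph{Stability and instability of the sub-extremal Reissner-Nordstr\"om black hole interior for the Einstein-Maxwell-Klein-Gordon equations in spherical symmetry}, Commun.\ Math.\ Phys.\ {\bf 360} (2018) 103.
\bibitem{ZZ} H.~Zhang and Z.~Zhong, \emph{Strong cosmic censorship in de Sitter space: as strong as ever}, arXiv:1910.01610.
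\bibitem{KU} C.~Kehle and R.~Unger, \emph{Gravitational collapse to extremal black holes and the third law of black hole thermodynamics}, arXiv:2211.15742.
\bibitem{Marin} R.~Marin, \emph{$C^k$-regular extremal black holes in maximally-symmetric spacetime and the third law of black hole thermodynamics}, arXiv:2411.17938.
\bibitem{GRS} M.~Gadioux, H.~S.~Reall and J.~E.~Santos, \emph{Formation of extremal Reissner-Nordstr\"om black holes: insights from numerics}, arXiv:2512.10008.
\bibitem{Tapia} M.~Tapia del Moral, \emph{Gravitational collapse to extremal black holes with $\Lambda>0$: counterexamples to the third law without charge}, arXiv:2611.34542.
\bibitem{DSR} M.~Dafermos and Y.~Shlapentokh-Rothman, \emph{Rough initial data and the strength of the blue-shift instability on cosmological black holes with $\Lambda>0$}, arXiv:1805.08764.
\bibitem{Kommemi} J.~Kommemi, \emph{The global structure of spherically symmetric charged scalar field spacetimes}, Commun.\ Math.\ Phys.\ {\bf 323} (2013) 35.
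\bibitem{Zhu} Z.~Zhu, S.-J.~Zhang, C.~E.~Pellicer, B.~Wang and E.~Abdalla, \emph{Stability of Reissner-Nordstr\"om black hole in de Sitter background under charged scalar perturbation}, arXiv:1405.4931.
\bibitem{KZ} R.~A.~Konoplya and A.~Zhidenko, \emph{Charged scalar field instability between the event and cosmological horizons}, arXiv:1406.0019.
\bibitem{Detweiler} S.~Detweiler, \emph{Black holes and gravitational waves. III. The resonant frequencies of rotating holes}, Astrophys.\ J.\ {\bf 239} (1980) 292.
\bibitem{Yang} H.~Yang, A.~Zimmerman, A.~Zengino\u{g}lu, F.~Zhang, E.~Berti and Y.~Chen, \emph{Quasinormal modes of nearly extremal Kerr spacetimes: spectrum bifurcation and power-law ringdown}, arXiv:1307.8086.
\bibitem{Olver} F.~W.~J.~Olver, \emph{Asymptotics and special functions}, Academic Press (1974).
\bibitem{DLMF} F.~W.~J.~Olver et al.\ (eds.), \emph{NIST handbook of mathematical functions}, Cambridge University Press (2010).
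\bibitem{DR} M.~Dafermos and I.~Rodnianski, \emph{Lectures on black holes and linear waves}, arXiv:0811.0354.
\bibitem{MZ} C.~Mascia and K.~Zumbrun, \emph{Stability of large-amplitude shock profiles of general relaxation systems}, SIAM J.\ Math.\ Anal.\ {\bf 37} (2005) 889.
\bibitem{Hennion} H.~Hennion, \emph{Sur un th\'eor\`eme spectral et son application aux noyaux lipchitziens}, Proc.\ Amer.\ Math.\ Soc.\ {\bf 118} (1993) 627.
\bibitem{HWZ} S.~Hollands, R.~M.~Wald and J.~Zahn, \emph{Quantum instability of the Cauchy horizon in Reissner-Nordstr\"om-de Sitter spacetime}, arXiv:1912.06047.
\end{thebibliography}

\end{document}
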